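\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.7cm]{geometry}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\newcommand{\HH}{\mathbb H}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\CG}{\mathcal G}
\newcommand{\CO}{\mathcal O}
\newcommand{\me}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}[theorem]

\title{Exponentially better lower bound on ball packing density\\ in hyperbolic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Bowen--Radin density of packings of the $m$-dimensional hyperbolic space by balls of radius $R$ is at least $2^{-m}/(4m^{3/2}(1+R)^2)$ for all $m\ge2$ and $R>0$. For every fixed $R$, this exceeds the bound of Gil Fern\'andez, Kim, Liu and Pikhurko by the exponential factor $(\cosh R)^{m-o(m)}$, and we show that any further exponential gain would also improve Minkowski's Euclidean bound exponentially. The proof colours a Poisson point process at random along the blocks of its distance graph.
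\end{abstract}

\section{Introduction}

Given a real $R>0$, call a subset $X$ of a metric space an \emph{$R$-packing} if its points have pairwise distances at least $2R$. When the space carries a natural measure, the packing problem asks how large a proportion of it can be occupied by $B_R(X)$, the union of the closed balls of radius $R$ centred at the points of~$X$.

For the Euclidean space $\RR^m$, one maximises this proportion inside a cube and lets the cube grow. The limit $D(\RR^m)$ is independent of $R$. Doubling the balls of a maximal packing produces a covering, which gives Minkowski's bound $D(\RR^m)\ge2^{-m}$. All known improvements of this bound are by polynomial factors. Rogers~\cite{Rogers} gained a factor of order $m$, Campos, Jenssen, Michelen and Sahasrabudhe~\cite{CJMS} a factor of order $m\ln m$, and Klartag~\cite{Klartag} proved that
\begin{equation}\label{eq:Klartag}
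 D(\RR^m)\ge c\,m^2\,2^{-m}
\end{equation}
for an absolute constant $c>0$. An extra factor $\ln\ln m$ was obtained by Abuya, Gargava and Zhao~\cite{AGZ} for infinitely many $m$, and by Gargava, Gr\"obner and Simkin~\cite{GGS} for all large~$m$. The classical upper bound, due to Kabatjanski\u{\i} and Leven\v{s}te\u{\i}n~\cite{KL}, is $2^{-(0.5990...+o(1))m}$.

This paper is about the $m$-dimensional hyperbolic space $\HH^m$, where $m\ge2$, with its distance $d$ and volume $\mu$. Here a positive fraction of a large ball lies close to its boundary, and exhaustion by bounded regions does not lead to a satisfactory notion of density. We work with the definition of Bowen and Radin~\cite{BR}: the \emph{$R$-packing density} $D_R(\HH^m)$ is the largest probability with which a given point can be covered by a random $R$-packing whose distribution is isometry-invariant. Details are given in Section~\ref{se:D}.

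On the side of upper bounds, B\"or\"oczky~\cite{Boroczky} proved the simplex bound, Cohn and Zhao~\cite{CZ} showed that $D_R(\HH^m)\le2^{-(0.5990...+o(1))m}$ for every $R$, and Wackenhuth~\cite{Wackenhuth} established the linear programming bound conjectured in~\cite{CZ}.

The lower bounds have been much weaker than their Euclidean counterparts. Let $\mu(B_r)$ be the volume of a ball of radius $r$ in $\HH^m$. The covering argument shows that $D_R(\HH^m)$ is at least $L_R(\HH^m):=\mu(B_R)/\mu(B_{2R})$, see \cite[Lemma~8]{GKLP}, and by Lemma~\ref{lm:Volume} below we have
\begin{equation}\label{eq:L}
 \frac{2^{-m}}{\cosh^{m-1}R}\le L_R(\HH^m)\le\frac{4\cdot2^{-m}}{\cosh^{m-1}R}.
\end{equation}
As far as we know, the best lower bound for large $m$ is that of Gil Fern\'andez, Kim, Liu and Pikhurko~\cite[Theorem~1]{GKLP}, who adapted the method of~\cite{CJMS} to prove that, uniformly in~$R$,
\begin{equation}\label{eq:GKLP}
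 D_R(\HH^m)\ge(1-o(1))\,m\ln\left(\sqrt m\cosh(2R)\right)L_R(\HH^m).
\end{equation}
For every fixed $R$, this is exponentially smaller than $2^{-m}$. Our main result removes the exponential loss.

\begin{theorem}\label{th:main}
For every integer $m\ge2$ and every $R\in(0,\infty)$, we have
\[
 D_R(\HH^m)\ \ge\ \frac{2^{-m}}{4\,(2+m\ln\cosh R)\,\min\{\cosh R,\ \sqrt m\,(1+R)\}}\ \ge\ \frac{2^{-m}}{4\,m^{3/2}(1+R)^2}.
\]
\end{theorem}

By~\eqref{eq:L}, the theorem implies that
\begin{equation}\label{eq:gain}
 D_R(\HH^m)\ge\frac{\cosh^{m-2}R}{16\,(2+m\ln\cosh R)}\,L_R(\HH^m).
\end{equation}
Thus, for fixed $R$, the gain over the covering bound is $\Omega(m^{-1}\cosh^mR)$, while in~\eqref{eq:GKLP} it has order $m\ln m$. For fixed $m$ and $R\to\infty$, our bound decays like $R^{-2}$, while~\eqref{eq:GKLP} decays like $R\,\me^{-(m-1)R}$.

The next result, proved by an elementary projection argument in the spirit of~\cite{CZ}, shows that the base $2$ in Theorem~\ref{th:main} cannot be lowered, for any radius, without an exponential improvement of Minkowski's bound.

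\begin{theorem}\label{th:upper}
For every $m\ge2$ and $R\in(0,\infty)$, we have $D_R(\HH^m)\le16\sqrt m\,D(\RR^{m-1})$.
\end{theorem}

If $R$ tends to $0$ quickly with $m$, then $\cosh^mR$ is small and~\eqref{eq:gain} is weaker than~\eqref{eq:GKLP}. In this range we import dense Euclidean packings instead.

\begin{theorem}\label{th:small}
Let $m\ge2$, $1<F<2^mD(\RR^m)$ and $R>0$ satisfy $\sinh^2R\le(\ln F)/(8m)$. Then
\[
 D_R(\HH^m)\ge\frac{F\,2^{-m}}{64}\,\exp\left(-\sqrt{8m\ln F}\,\sinh R\right).
\]
\end{theorem}

For instance, together with~\cite{GGS} this gives $D_R(\HH^m)=\Omega(m^2\ln\ln m\cdot2^{-m})$ whenever $R=O(1/\sqrt{m\ln m})$. Theorems~\ref{th:main} and~\ref{th:small} combine as follows.

\begin{corollary}\label{co:all}
Let $m$ be sufficiently large. If $0<R\le\frac15\sqrt{(\ln m)/m}$ or $R\ge\frac32\sqrt{(\ln m)/m}$, then
\[
 D_R(\HH^m)\ge m^{1/9}\cdot m\ln\left(\sqrt m\cosh(2R)\right)L_R(\HH^m).
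\]
\end{corollary}

We do not claim an improvement of~\eqref{eq:GKLP} between these two thresholds. Also, unlike the packings in~\cite{GKLP}, ours are not periodic; for $m\ge3$ it is open whether periodic packings approach the Bowen--Radin density, see~\cite{BMP}.

As in~\cite{CJMS,GKLP}, the proof of Theorem~\ref{th:main} starts from a Poisson point process, joins points at distance at most $2R$, deletes some bad points and looks for an independent set. The difference is that we stay in $\HH^m$ and exploit its non-amenability. The resulting graph has few long cycles even when its average degree $\Delta$ is nearly $\cosh^mR$. Once these are destroyed, it consists of finite blocks glued together in a tree-like way, and such a graph has a canonical random proper colouring with about $\ln\Delta$ colours. A colour class retains a fraction of about $1/\ln\Delta$ of the points, whereas the independent set used in~\cite{GKLP} retains about $(\ln\Delta)/\Delta$.

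Both ingredients have precedents. Our colouring extends the familiar invariant independent set on a regular tree, namely a random side of its bipartition. That invariant packings can be denser than all those generated locally from a Poisson process was proved for $\HH^2$ by Bowen, Michelen and Perkins~\cite{BMP}. Controlling cycles by a spectral radius is a standard device in non-amenable percolation, going back to Benjamini and Schramm~\cite{BS}; see also Lyons~\cite{Lyons}. Percolation of Poisson graphs in $\HH^m$ was studied by Tykesson~\cite{Tykesson} and by Dickson~\cite{Dickson}, who uses the $L^2$-norm of the adjacency operator, as we do. We are not aware of an earlier application of these cycle estimates to packing.

\medskip\noindent\textbf{Organisation of the paper.}
Sections~\ref{se:Hm} and~\ref{se:D} set up the hyperbolic space and the Bowen--Radin density. Section~\ref{se:Colour} shows how to extract a packing from a point process without long cycles, and Section~\ref{se:Estimates} contains the volume calculations. Theorem~\ref{th:main} is proved in Section~\ref{se:Proof}, Theorem~\ref{th:upper} in Section~\ref{se:Upper}, and the remaining two results in Section~\ref{se:Small}.

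\section{Hyperbolic space}\label{se:Hm}

The facts below are standard and can be found in Ratcliffe~\cite{Ratcliffe}. We use the upper half-space model $\HH^m=\{(v,y):v\in\RR^{m-1},\ y>0\}$ and call $y$ the \emph{height} of $(v,y)$. The distance between $z=(v,y)$ and $z'=(v',y')$ and the volume element are given by
\begin{equation}\label{eq:dist}
 4\sinh^2\frac{d(z,z')}2=\frac{|v-v'|^2+(y-y')^2}{yy'}
 \qquad\text{and}\qquad
 \dd\mu=y^{-m}\dd v\dd y.
\end{equation}
In particular, the closed ball $B_r(z)$ is the Euclidean ball with centre $(v,y\cosh r)$ and radius $y\sinh r$. Writing $V_k$ for the volume of the unit ball in $\RR^k$, we have
\begin{equation}\label{eq:Vol}
 \mu(B_r)=mV_m\int_0^r\sinh^{m-1}t\dd t.
\end{equation}

The \emph{origin} is $\CO:=(0,1)$, and $\CG$ is the group of orientation-preserving isometries of $\HH^m$. It contains the maps $(v,y)\mapsto(v_0+y_0v,\,y_0y)$ for all $(v_0,y_0)\in\HH^m$; these move $\CO$ to an arbitrary point and preserve ratios of heights. The group $\CG$ is unimodular. Hence its Haar measure $\mu_\CG$ can be normalised so that, for every $x\in\HH^m$, both $\gamma\mapsto\gamma.x$ and $\gamma\mapsto\gamma^{-1}.x$ push $\mu_\CG$ forward to~$\mu$.

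\section{Definition of the Bowen--Radin density}\label{se:D}

By an \emph{invariant process} we mean a random locally finite set $X\subseteq\HH^m$ with a $\CG$-invariant distribution, such that $\EE|X\cap\Lambda|<\infty$ for every bounded Borel set $\Lambda$. Measurability refers to the usual $\sigma$-algebra, generated by the counts $|X\cap\Lambda|$. The measure $\Lambda\mapsto\EE|X\cap\Lambda|$ is invariant, so it equals $\lambda\mu$ for a constant $\lambda$, the \emph{intensity} of $X$. An \emph{invariant $R$-packing} is an invariant process which is almost surely an $R$-packing.

An $R$-packing is \emph{relatively dense} if it meets every closed ball of radius $2R$. Bowen and Radin~\cite[Definition~5]{BR} define $D_R(\HH^m)$ as the supremum of $\PP[\,\CO\in B_R(X)\,]$ over all ergodic invariant $R$-packings $X$ which are almost surely relatively dense. By the ergodic decomposition, the supremum is unchanged when ergodicity is dropped~\cite[Lemma~3]{GKLP}. The following routine lemma, anticipated in~\cite[Section~3]{GKLP}, lets us drop relative density as well.

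\begin{lemma}\label{lm:Intensity}
The density $D_R(\HH^m)$ is the supremum of $\lambda\,\mu(B_R)$, where $\lambda$ ranges over the intensities of all invariant $R$-packings.
\end{lemma}

\begin{proof}
Let $X$ be an invariant $R$-packing of intensity $\lambda$. The interior of $B_R(\CO)$ contains at most one point of $X$, and its boundary almost surely contains none. Hence
\[
 \PP[\,\CO\in B_R(X)\,]=\EE|X\cap B_R(\CO)|=\lambda\,\mu(B_R).
\]
It remains to enlarge $X$ to a relatively dense invariant $R$-packing.

Take Poisson processes $\Pi_1,\Pi_2,\dots$ of intensity $1$, independent of each other and of $X_0:=X$. Obtain $X_k$ from $X_{k-1}$ by adding each $p\in\Pi_k$ that has distance at least $2R$ from every point of $X_{k-1}\cup(\Pi_k\setminus\{p\})$. Then $X_\infty:=\bigcup_kX_k$ is an invariant $R$-packing containing $X$.

Fix $x\in\HH^m$ and $\delta>0$. Almost surely there is $k$ such that $\Pi_k\cap B_{2R+\delta}(x)$ consists of one point $p$, which lies in $B_\delta(x)$. All other points of $\Pi_k$ are further than $2R$ from $p$, so either $p\in X_k$ or $d(p,X_{k-1})<2R$. In both cases $d(x,X_\infty)\le2R+\delta$. Applying this to a countable dense set of points $x$ and all rational $\delta>0$, we see that almost surely $d(x,X_\infty)\le2R$ for all $x\in\HH^m$. As $X_\infty$ is locally finite, it is relatively dense.
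\end{proof}

\section{Lower bounds via random colourings}\label{se:Colour}

Throughout, a cycle in a graph has no repeated vertices, and a \emph{$q$-colouring} is a map from the vertices to $\{1,\dots,q\}$ that gives adjacent vertices different values. The next lemma says that, for a graph without long cycles, a uniformly random $q$-colouring makes sense even when the graph is infinite.

\begin{lemma}\label{lm:Colour}
Let $q\ge2$ be an integer and let $H$ be a countable locally finite graph with no cycle of length greater than $q$. Then every finite subgraph of $H$ has a $q$-colouring, and there is a unique probability measure $\nu_H$ on the $q$-colourings of $H$ with the following property.
\begin{itemize}
\item[$(*)$] For every finite $T\subseteq V(H)$ there is a finite $T'\supseteq T$ such that, for all finite $S\supseteq T'$, the restriction to $T$ of a uniformly random $q$-colouring of $H[S]$ is distributed as the marginal of $\nu_H$ on~$T$.
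\end{itemize}
Under $\nu_H$, the colour of each vertex is uniformly distributed.
\end{lemma}

\begin{proof}
A finite graph of minimum degree at least $q$ contains a cycle of length at least $q+1$: join an end of a longest path to its furthest neighbour along the path. So every non-empty finite subgraph of $H$ has a vertex of degree less than $q$, and is $q$-colourable by induction.

Recall that the \emph{blocks} of $H$ are its maximal $2$-connected subgraphs, its bridges and its isolated vertices. Each edge lies in exactly one block, each cycle lies within one block, and any two vertices of a $2$-connected block lie on a common cycle. Hence every block of $H$ has diameter at most $q/2$ and, by local finiteness, is finite.

Let $T\subseteq V(H)$ be finite. In each component $C$ of $H$ that meets $T$, choose a finite connected subgraph containing $T\cap V(C)$, and enlarge it by adding the whole block of each of its edges. The resulting graph $H_C$ is finite and connected, and it contains the block of each of its edges. Let $T'$ be the union of the sets $V(H_C)$.

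Every component of $H-T'$ has at most one neighbour in $T'$. Indeed, otherwise two distinct vertices of some $H_C$ are joined by a path whose interior is non-empty and avoids $T'$. Together with a path in $H_C$, it forms a cycle through an edge of $H_C$. This cycle lies in the block of that edge and thus in $H_C$, a contradiction.

Now let $S\supseteq T'$ be finite, and fix a $q$-colouring of $H[T']$. The number of its extensions to $H[S]$ is the product of the numbers of its extensions to the components of $H[S\setminus T']$. Each factor depends on the colour of at most one vertex of $T'$ and so, by permuting the colours, does not depend on the fixed colouring at all. Consequently, a uniform $q$-colouring of $H[S]$ restricts to a uniform $q$-colouring of $H[T']$, and its distribution on $T$ is the same for all finite $S\supseteq T'$.

The distributions obtained in this way for different $T$ are consistent, as any two of them can be read off from a common large $S$. Kolmogorov's extension theorem gives a unique measure $\nu_H$ with these marginals. It is concentrated on $q$-colourings (take $T$ to be an edge), and it is invariant under permutations of the colours.
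\end{proof}

For a locally finite set $Y\subseteq\HH^m$, let $G_Y$ be the graph on $Y$ in which distinct points are adjacent when their distance is at most $2R$. This graph is countable and locally finite, and its independent sets are $R$-packings.

\begin{lemma}\label{lm:Transfer}
Let $q\ge2$ be an integer and let $Y$ be an invariant process of intensity $\lambda$. If $G_Y$ almost surely has no cycle of length greater than $q$, then $D_R(\HH^m)\ge\lambda\,\mu(B_R)/q$.
\end{lemma}

\begin{proof}
Given $Y$, sample a colouring from $\nu_{G_Y}$ and let $X$ be the set of points of colour $1$. For a bounded Borel set $\Lambda$, property $(*)$ shows that the conditional distribution of $X\cap\Lambda$ is the limit, as $n\to\infty$, of the corresponding distributions for uniform $q$-colourings of the finite graphs $G_{Y\cap B_n(\CO)}$. So it depends measurably on $Y$, and $X$ is a well-defined random $R$-packing.

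Property $(*)$ refers only to the abstract graph. Each $\gamma\in\CG$ induces an isomorphism from $G_Y$ to $G_{\gamma.Y}$, which by uniqueness carries $\nu_{G_Y}$ to $\nu_{G_{\gamma.Y}}$. Since $Y$ is invariant, so is $X$. Finally, conditionally on $Y$, each of its points belongs to $X$ with probability $1/q$. Thus $X$ has intensity $\lambda/q$, and Lemma~\ref{lm:Intensity} applies.
\end{proof}

\section{Various estimates}\label{se:Estimates}

The ratio $I_m:=V_m/V_{m-1}=\int_0^\pi\sin^mt\dd t$ decreases with $m$ and satisfies Wallis' identity $I_{m-1}I_m=2\pi/m$. Therefore, for $m\ge2$,
\begin{equation}\label{eq:Wallis}
 \frac2{\sqrt m}\le\sqrt{\frac{2\pi}{m+1}}\le\frac{V_m}{V_{m-1}}\le\sqrt{\frac{2\pi}m}.
\end{equation}

\begin{lemma}\label{lm:Volume}
For all $m\ge2$ and $r>0$, we have
\begin{equation}\label{eq:VolBounds}
 V_m\,\frac{\sinh^mr}{\cosh r}\le\mu(B_r)\le2V_m\,\frac{\sinh^mr}{\cosh r}.
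\end{equation}
Moreover, \eqref{eq:L} holds for all $R>0$.
\end{lemma}

\begin{proof}
The derivative of $\sinh^mt/\cosh t$ is $(m-\tanh^2t)\sinh^{m-1}t$, and $m/2\le m-\tanh^2t\le m$. Comparing with~\eqref{eq:Vol} gives~\eqref{eq:VolBounds}. The upper bound in~\eqref{eq:L} follows from~\eqref{eq:VolBounds}, because $\sinh(2R)=2\sinh R\cosh R$ and $\cosh(2R)\le2\cosh^2R$. For the lower bound, note that
\[
 \mu(B_{2R})=2mV_m\int_0^R(2\sinh t\cosh t)^{m-1}\dd t\le2^m\cosh^{m-1}R\cdot\mu(B_R).\qedhere
\]
\end{proof}

We will also need to know how the volume of a ball is distributed by height. For $|s|\le R$, put
\[
 \psi(s):=2^mV_{m-1}\left(\sinh^2R-\sinh^2s\right)^{(m-1)/2},
 \qquad\text{and let}\qquad
 \rho:=\int_{-R}^R\psi(s)\dd s.
\]

\begin{lemma}\label{lm:Height}
For every $z=(v,y)\in\HH^m$ and every Borel function $f:\RR\to[0,\infty)$, we have
\[
 \int_{B_{2R}(z)}f\left(\tfrac12\ln(y'/y)\right)\dd\mu(v',y')=\int_{-R}^Rf(s)\,\me^{-(m-1)s}\,\psi(s)\dd s.
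\]
\end{lemma}

\begin{proof}
By applying an isometry that preserves ratios of heights, we may assume that $z=\CO$. Write $y'=\me^{2s}$, so that $(y'-1)^2=4y'\sinh^2s$. By~\eqref{eq:dist}, the point $(v',y')$ lies in $B_{2R}(\CO)$ exactly when $|v'|^2\le4\me^{2s}(\sinh^2R-\sinh^2s)$. For $|s|\le R$, these $v'$ form a Euclidean ball of volume $\frac12\me^{(m-1)s}\psi(s)$, and for $|s|>R$ there are none. It remains to multiply by $(y')^{-m}\dd y'=2\me^{-2(m-1)s}\dd s$ and integrate.
\end{proof}

\begin{lemma}\label{lm:Rho}
Let $K:=\min\{\cosh R,\ \sqrt m\,(1+R)\}$. Then $\rho\le2^mK\,\mu(B_R)$. Also, for $0\le h\le R$,
\begin{equation}\label{eq:Tail}
 \int_h^R\psi(s)\dd s\le2^mV_m\sinh^mR\cdot\exp\left(-\frac{mh^2}{2\sinh^2R}\right).
\end{equation}
\end{lemma}

\begin{proof}
Substitute $u=\sinh s$, for which $\dd s\le\dd u$. This shows that, for $-R\le h\le R$, the integral $2^{-m}\int_h^R\psi(s)\dd s$ is at most the Euclidean volume of
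\[
 \{x\in\RR^m:\ |x|\le\sinh R,\ x_1\ge\sinh h\}.
\]
If $h\ge0$, this cap fits into a ball of radius $(\sinh^2R-\sinh^2h)^{1/2}$, and~\eqref{eq:Tail} follows from $1-t\le\me^{-t}$ and $\sinh h\ge h$. If $h=-R$, we get $\rho\le2^mV_m\sinh^mR\le2^m\cosh R\cdot\mu(B_R)$ by~\eqref{eq:VolBounds}.

On the other hand, by~\eqref{eq:Wallis} and~\eqref{eq:VolBounds},
\[
 \rho\le2R\,\psi(0)\le2^m\sqrt m\,R\,V_m\sinh^{m-1}R\le2^m\sqrt m\,R\coth R\cdot\mu(B_R),
\]
and $R\coth R=R+2R/(\me^{2R}-1)\le R+1$.
\end{proof}

\section{Proof of Theorem~\ref{th:main}}\label{se:Proof}

The only property of Poisson processes needed in this section is the \emph{multivariate Mecke identity}, see~\cite[Theorems~4.4 and~4.5]{LP}. It states that, if $\Pi$ is a Poisson process with a $\sigma$-finite atomless intensity measure $\nu$ on a standard Borel space and $f\ge0$ is measurable, then
\begin{equation}\label{eq:Mecke}
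 \EE\sum_{\substack{x_1,\dots,x_k\in\Pi\\ \text{distinct}}}f\big(x_1,\dots,x_k,\Pi\setminus\{x_1,\dots,x_k\}\big)=\int\EE f(x_1,\dots,x_k,\Pi)\dd\nu^k(x_1,\dots,x_k).
\end{equation}

The plan is to take a Poisson process whose intensity is slightly below $1/\rho$, to discard all points that lie on long cycles, and to apply Lemma~\ref{lm:Transfer} to what is left. Fix $m\ge2$ and $R>0$. With $K$ as in Lemma~\ref{lm:Rho}, define
\[
 \lambda:=\frac1{\me\,2^mK\,\mu(B_R)},\qquad
 \Delta:=\lambda\,\mu(B_{2R}),\qquad
 q:=\lceil(m-1)\ln\cosh R\,\rceil+1.
\]
Note that $2\le q\le2+m\ln\cosh R$. By Lemma~\ref{lm:Rho}, by~\eqref{eq:L} and since $K\ge1$, we have
\begin{equation}\label{eq:Parameters}
 \lambda\rho\le\me^{-1}\qquad\text{and}\qquad\Delta\le\me^{-1}\cosh^{m-1}R\le\me^{q-2}.
\end{equation}

\begin{lemma}\label{lm:Discretisation}
There is an invariant process $Y$ of intensity at least $0.7\lambda$ such that $G_Y$ has no cycle of length greater than~$q$.
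\end{lemma}

Granting this, Lemma~\ref{lm:Transfer} yields
\[
 D_R(\HH^m)\ge\frac{0.7\,\lambda\,\mu(B_R)}q=\frac{0.7}{\me}\cdot\frac{2^{-m}}{qK}\ge\frac{2^{-m}}{4\,(2+m\ln\cosh R)\,K},
\]
which is the first inequality of Theorem~\ref{th:main}. The second one holds because $2+m\ln\cosh R\le m(1+R)$. So the theorem is reduced to Lemma~\ref{lm:Discretisation}.

\begin{proof}[Proof of Lemma~\ref{lm:Discretisation}]
Let $\Pi$ be the Poisson process on $\HH^m$ with intensity measure $\lambda\mu$. Call a point of $\Pi$ \emph{bad} if it lies on a cycle of $G_\Pi$ of length greater than $q$, and let $Y$ consist of the remaining points. Then $Y$ is an invariant process, and $G_Y$, being a subgraph of $G_\Pi$ without bad vertices, has no such cycle. We have to show that the bad points have intensity at most $0.3\lambda$.

Let $a(x,x')$ be $1$ if $d(x,x')\le2R$ and $0$ otherwise, and consider the operator
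\[
 (Af)(x):=\int_{\HH^m}a(x,x')f(x')\dd\mu(x').
\]
It multiplies constant functions by $\mu(B_{2R})$. The key point is that on $L^2(\HH^m,\mu)$ it is bounded by the much smaller number~$\rho$.

\begin{claim}\label{cl:Norm}
For every $f\in L^2(\HH^m,\mu)$, we have $\|Af\|_2\le\rho\,\|f\|_2$.
\end{claim}

\begin{proof}
We use Schur's test with the function $\phi(v,y):=y^{(m-1)/2}$. Lemma~\ref{lm:Height}, applied to $s\mapsto\me^{(m-1)s}$, states that $A\phi=\rho\,\phi$. So the Cauchy--Schwarz inequality gives
\[
 |(Af)(x)|^2\le\rho\,\phi(x)\int_{\HH^m}a(x,x')\,\frac{|f(x')|^2}{\phi(x')}\dd\mu(x').
\]
Integrating over $x$, and using the symmetry of $a$ and the identity $A\phi=\rho\,\phi$ again, we obtain $\|Af\|_2^2\le\rho^2\|f\|_2^2$.
\end{proof}

\begin{claim}\label{cl:Cycles}
Let $\ell\ge3$ and let $\Lambda\subseteq\HH^m$ be a bounded Borel set. The expected number of points of $\Pi\cap\Lambda$ lying on a cycle of length $\ell$ in $G_\Pi$ is at most $\frac12\,\Delta\,(\lambda\rho)^{\ell-2}\cdot\lambda\,\mu(\Lambda)$.
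\end{claim}

\begin{proof}
Each such point $x_1$ is the first term of at least two sequences $(x_1,\dots,x_\ell)$ of distinct points of $\Pi$ with $a(x_1,x_2)\cdots a(x_{\ell-1},x_\ell)\,a(x_\ell,x_1)=1$, since a cycle can be traversed in two directions. By~\eqref{eq:Mecke}, the expected number of such sequences with $x_1\in\Lambda$ is
\[
 \lambda^\ell\int_\Lambda\left(\int_{(\HH^m)^{\ell-1}}a(x_1,x_2)\cdots a(x_{\ell-1},x_\ell)\,a(x_\ell,x_1)\dd\mu(x_2)\cdots\dd\mu(x_\ell)\right)\dd\mu(x_1).
\]
If $g$ denotes the indicator function of $B_{2R}(x_1)$, then the inner integral equals $\langle g,A^{\ell-2}g\rangle$. By Claim~\ref{cl:Norm}, this is at most $\rho^{\ell-2}\|g\|_2^2=\rho^{\ell-2}\mu(B_{2R})$. The claim follows from $\Delta=\lambda\,\mu(B_{2R})$.
\end{proof}

Summing Claim~\ref{cl:Cycles} over all $\ell>q$ and using~\eqref{eq:Parameters}, we conclude that the intensity of bad points is at most
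\[
 \frac{\lambda\Delta}2\sum_{\ell=q+1}^\infty(\lambda\rho)^{\ell-2}\le\frac{\lambda\,\me^{q-2}}2\cdot\frac{\me^{-(q-1)}}{1-\me^{-1}}=\frac{\lambda}{2(\me-1)}<0.3\lambda.
\]
This proves Lemma~\ref{lm:Discretisation}, and with it Theorem~\ref{th:main}.
\end{proof}

\section{Proof of Theorem~\ref{th:upper}}\label{se:Upper}

Let $X$ be an invariant $R$-packing of intensity $\lambda$. We project the points of $X$ in a thin horizontal slab to $\RR^{m-1}$. Put $h:=\min\{1/m,\ m^{-1/2}\sinh R\}$. If $(v,y)$ and $(v',y')$ are distinct points of $X$ with heights in $[1,1+h]$, then~\eqref{eq:dist} gives
\[
 |v-v'|^2\ge4\sinh^2R-h^2\ge4r^2,\qquad\text{where }r:=\left(1-\frac1{4m}\right)^{1/2}\sinh R.
\]
So the projections are distinct and form an $r$-packing in $\RR^{m-1}$. The expected number of them in $[-n,n]^{m-1}$ is
\[
 \lambda\,(2n)^{m-1}\int_1^{1+h}y^{-m}\dd y\ge\frac{\lambda h}{\me}\,(2n)^{m-1}.
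\]
For each $n$, choose an outcome with at least this many points, and let $n\to\infty$. Since $(1-\frac1{4m})^{m/2}\ge\frac78$, we obtain
\[
 D(\RR^{m-1})\ge\frac{\lambda h}{\me}\,V_{m-1}\,r^{m-1}\ge\frac7{8\me}\,\lambda h\,V_{m-1}\sinh^{m-1}R.
\]
Now~\eqref{eq:VolBounds}, \eqref{eq:Wallis} and the inequality $\tanh R\le mh$ imply that
\[
 \lambda\,\mu(B_R)\le2\lambda V_m\sinh^{m-1}R\,\tanh R\le\frac{16\me}7\sqrt{2\pi m}\;D(\RR^{m-1})\le16\sqrt m\,D(\RR^{m-1}).
\]
Theorem~\ref{th:upper} follows by Lemma~\ref{lm:Intensity}.\qed

\section{Proofs of Theorem~\ref{th:small} and Corollary~\ref{co:all}}\label{se:Small}

\begin{proof}[Proof of Theorem~\ref{th:small}]
We cut a thin patch out of a Euclidean packing, scatter copies of it according to a Poisson process on $\CG$, and delete the points that come too close to another copy. As $F<2^m$, the hypothesis gives $\sinh^2R<(\ln2)/8$, so $\cosh R<1.05$ and $\sinh(2R)<2/3$. Set
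\[
 b:=1+\frac1m,\qquad\lambda:=\frac{F\,2^{-m}}{V_m\sinh^mR},\qquad w:=V_{m-1}m^{m-1},\qquad h_0:=\sqrt{\frac{2\ln F}m}\,\sinh R.
\]

There is a periodic packing of $\RR^m$ with density at least $F2^{-m}$. By scaling it, translating it uniformly at random and thinning it at random, we get a random $(b\sinh R)$-packing $E\subseteq\RR^m$, in the Euclidean metric, whose intensity measure is $\lambda b^{-m}$ times the Lebesgue measure. Let
\[
 \Omega:=\{(v,y):\ |v|\le m,\ 1\le y\le b\}\qquad\text{and}\qquad P:=E\cap\Omega.
\]
By~\eqref{eq:dist}, the finite set $P$ is an $R$-packing in $\HH^m$. Since $y^{-m}\ge b^{-m}\ge1/\me$ on $\Omega$, for every Borel set $\Lambda\subseteq\HH^m$ we have
\begin{equation}\label{eq:Patch}
 \EE|P\cap\Lambda|\le\lambda\,\mu(\Lambda\cap\Omega),\qquad\text{and also}\qquad\EE|P|\ge\frac{\lambda w}{\me m}.
\end{equation}

Define $p(z):=\PP[\,P\cap B_{2R}(z)\ne\emptyset\,]$ and $Z:=\int_{\HH^m}p\dd\mu>0$. Let us show that
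\begin{equation}\label{eq:Z}
 Z\le\frac{3\me w}m\,\me^{2mh_0}.
\end{equation}
If $z=(v,y)$ is within distance $2R$ of a point $(v',y')\in\Omega$, then $|v-v'|\le b\sinh(2R)<1$. So $p(v,y)$ vanishes unless $v$ lies in the ball $|v|\le m+1$, whose volume is at most $\me w$.

Next, suppose that $y=\me^{-2h}$ with $h\ge h_0$. All points of $\Omega$ have height at least $\me^{2h}y$, so $p(z)=0$ if $h>R$. Otherwise, \eqref{eq:Patch}, Lemma~\ref{lm:Height} and~\eqref{eq:Tail} give
\[
 p(z)\le\lambda\int_h^R\psi(s)\dd s\le F\exp\left(-\frac{mh^2}{2\sinh^2R}\right)=\exp\left(-\frac{m(h-h_0)(h+h_0)}{2\sinh^2R}\right)\le\me^{-4m(h-h_0)},
\]
where the last step uses $h_0\ge4\sinh^2R$, which is equivalent to the hypothesis on $R$. Bounding $p$ by $1$ at all other heights, we obtain
\[
 \frac Z{\me w}\le\int_{\me^{-2h_0}}^\infty y^{-m}\dd y+\int_{h_0}^\infty2\,\me^{2(m-1)h}\,\me^{-4m(h-h_0)}\dd h\le\left(\frac1{m-1}+\frac1m\right)\me^{2mh_0},
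\]
which implies~\eqref{eq:Z}.

Now take a Poisson process of pairs $(\gamma_i,P_i)$ whose intensity measure is the product of $Z^{-1}\mu_\CG$ and the distribution of $P$. Let $X$ consist of those points $x\in\gamma_i.P_i$ for which no $\gamma_j.P_j$ with $j\ne i$ meets $B_{2R}(x)$. Then $X$ is an invariant $R$-packing. For a fixed $x\in\HH^m$, the number of sets $\gamma_j.P_j$ that meet $B_{2R}(x)$ is a Poisson variable with mean
\[
 Z^{-1}\int_\CG p(\gamma^{-1}.x)\dd\mu_\CG(\gamma)=1,
\]
so it is zero with probability $1/\me$. Hence~\eqref{eq:Mecke} with $k=1$ shows that
\[
 \EE|X\cap\Lambda|=\frac1{\me Z}\int_\CG\EE|(\gamma.P)\cap\Lambda|\dd\mu_\CG(\gamma)=\frac{\EE|P|}{\me Z}\,\mu(\Lambda)
\]
for every bounded Borel set $\Lambda$. By~\eqref{eq:Patch} and~\eqref{eq:Z}, the intensity of $X$ is at least $\lambda\,\me^{-2mh_0}/(3\me^3)$. Finally, Lemma~\ref{lm:Intensity} and~\eqref{eq:VolBounds} give
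\[
 D_R(\HH^m)\ge\frac{F\,2^{-m}}{3\me^3\cosh R}\,\me^{-2mh_0}.
\]
This is the required bound, as $3\me^3\cdot1.05<64$ and $2mh_0=\sqrt{8m\ln F}\,\sinh R$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:all}]
Write $M:=m\ln(\sqrt m\cosh(2R))\,L_R(\HH^m)$. All asymptotic statements below are for $m\to\infty$, uniformly in~$R$.

Suppose first that $R\le\frac15\sqrt{(\ln m)/m}$. By~\eqref{eq:Klartag}, we may apply Theorem~\ref{th:small} with $F=cm^2/2$. Then $\sqrt{8m\ln F}\,\sinh R\le(\frac45+o(1))\ln m$, so $D_R(\HH^m)\ge m^{6/5-o(1)}2^{-m}$. On the other hand, $M=O(m\ln m\cdot2^{-m})$ by~\eqref{eq:L}. Thus $D_R(\HH^m)/M\ge m^{1/5-o(1)}$.

Suppose now that $R\ge\frac32\sqrt{(\ln m)/m}$. Then $u:=m\ln\cosh R\ge(\frac98-o(1))\ln m$. From $\cosh(2R)\le\cosh^4R$ we get
\[
 m\ln\left(\sqrt m\cosh(2R)\right)\le\frac m2\ln m+4u\le(2+u)\,m\ln m.
\]
Therefore~\eqref{eq:gain} yields
\[
 \frac{D_R(\HH^m)}M\ge\frac{\me^{(1-2/m)u}}{16\,(2+u)^2\,m\ln m}=\frac{\me^{(1-o(1))u}}{m\ln m}\ge m^{1/8-o(1)}.
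\]
In both cases the ratio exceeds $m^{1/9}$ for large~$m$.
\end{proof}

\end{document}
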